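\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,a4wide,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\ee}{\mathfrak e}
\newcommand{\ta}{\mathfrak a}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\sz}{\mathsf z}
\newcommand{\st}{\mathsf t}
\newcommand{\sq}{\mathsf q}
\newcommand{\sv}{\mathsf v}
\newcommand{\pp}{\mathsf p}
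\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\sE}{\mathsf E}
\newcommand{\hd}{\hat\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\dV}{\,d\|V\|}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[Uniqueness of tangent flows]{Uniqueness of tangent flows for Brakke flows\\ outside a set of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a $k$-dimensional, possibly forced, integral Brakke flow in $\R^n$ and for every time $t$, the tangent flow at $(X,t)$ is unique for all $X$ outside a set of Hausdorff dimension at most $k-2$. When $k=1$ there are no exceptional points: every tangent flow of every one-dimensional integral Brakke flow is unique. Nothing is assumed about the codimension, the multiplicities, the junctions, or the way in which the flow was constructed. The proof rests on a {\L}ojasiewicz inequality, with a logarithmic gain, for the Gaussian area of integral varifolds near cylinders over arbitrary self-shrinking networks.
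\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Singularities of the mean curvature flow are studied through their tangent flows. Huisken's monotonicity formula \cite{Huisken} holds for the weak solutions of Brakke \cite{Brakke}, and it implies that parabolic dilations about a point subconverge to a self-similarly shrinking flow \cite{Ilmanen,White}. It does not say whether different subsequences have the same limit. This uniqueness problem is part of the second of the three basic questions on singularities listed by Stuvard and Tonegawa \cite{ST}. They solved it, under a structural hypothesis, when one tangent flow is a static triple junction of multiplicity one. In this paper we solve it for all integral Brakke flows of dimension one. In higher dimension we solve it, again for all integral Brakke flows, outside a set of codimension two in each time slice. The precise statement is Theorem \ref{thm:main}.

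\begin{theorem}[Main theorem, informal statement]\label{thm:informal}
Let $\{V_t\}$ be a $k$-dimensional integral Brakke flow in an open set $U\subset\R^n$. For \emph{every} time $t_0$ there is a set $\mathcal N_{t_0}\subset U$ of Hausdorff dimension at most $k-2$, empty if $k=1$, such that for $X\in U\setminus\mathcal N_{t_0}$:
\begin{itemize}
\item[(i)] the tangent flow at $(X,t_0)$ is unique for negative times;
\item[(ii)] it is the product of $\R^{k-1}$ with a self-shrinking, possibly static, network with integer multiplicities;
\item[(iii)] its Gaussian density belongs to a finite set which depends only on the dimensions and on an upper bound for the area ratios.
\end{itemize}
The same holds in the presence of a forcing term in $L^q_tL^p_X$ with $p\ge2$ and $\frac kp+\frac2q<1$.
\end{theorem}

Most known uniqueness theorems assume that one tangent flow belongs to a given class and has multiplicity one. Simon's method \cite{Simon83} was carried over to smooth compact shrinkers by Schulze \cite{Schulze}, to round cylinders by Colding and Minicozzi \cite{CM}, to cylinders over Abresch--Langer curves by Zhu \cite{Zhu}, and to asymptotically conical shrinkers by Chodosh and Schulze \cite{CS}. The preprint \cite{OpenAI} treats the first singular time of embedded surfaces in $\R^3$. Among singular models, there are results for triple junctions \cite{TW,ST}, for transverse Lagrangian planes \cite{LSS}, and for certain stable cones and the cylinders over them \cite{FH}. Even for planar networks the problem has remained open in general \cite{MNPS}; Pluda and Pozzetta \cite{PP} settled the case of compact nondegenerate blow-ups. Higher multiplicity is allowed in \cite{CSSZ}, for the blow-down of a smooth embedded ancient flow of plane curves. For arbitrary integral Brakke flows, Liu and Workman \cite{LW} prove uniqueness at almost every point with respect to the space-time measure, which gives no information on a prescribed time slice.

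The closest elliptic precedent is Simon's proof \cite{Simon95} of uniqueness at almost every point of the top singular stratum in multiplicity one classes. We take from it the idea of combining a {\L}ojasiewicz inequality for the cross-section with an average over the singular set. For area minimizing currents, uniqueness at $\mathcal H^{k-2}$-almost every point is proved in \cite{DMS,KW}.

\smallskip

The generality of Theorem \ref{thm:informal} brings three difficulties. First, there is no $\eps$-regularity theorem near a sheet of higher multiplicity, so the flow cannot be written as a graph over its tangent flow. Second, the no-hole property, on which \cite{Simon93,ST} rely, fails for general junctions: Scherk's surfaces are arbitrarily close to a pair of planes. Third, a shrinking network may have multiple rays, and the sheets of the flow near such a ray may be joined very far from the origin. This happens at the cusps of the curve shortening flow \cite{AV}, where the convergence to the tangent flow is extremely slow. We deal with all three in Theorem \ref{thm:loj}. It states that, if an integral varifold is a shrinker and is invariant in $k-1$ directions, both up to an error $\delta$ in $L^2$, then its Gaussian area is within
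\[
\delta\,|\log\delta|^{-1-\kappa}
\]
of a finite set. This gain over $\delta$ is small, but it suffices.

\begin{corollary}
Tangent flows are unique at every singular point of the curve shortening flow of a closed immersed curve in $\R^n$, and at every interior singular point of the curvature flow of a network. At the first singular time of the flow of a closed immersed $k$-manifold in $\R^n$, and at every positive time of the weak flows constructed in \cite{Ilmanen94,KimT,STcan}, they are unique outside a set of dimension at most $k-2$.
\end{corollary}

\subsection{Plan of the paper and strategy of proof}
Section \ref{sec:results} contains the precise statements. Self-shrinking networks are the stationary geodesic nets of the metric $e^{-|x|^2/2}dx^2$. Our first goal, reached in Theorem \ref{thm:net}, is to approximate a typical one-dimensional slice of the varifold, in a fixed ball, by a geodesic net which is balanced up to $O(\delta)$ and has a \emph{bounded} number of edges.

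Section \ref{sec:holes} provides a substitute for the no-hole property. It is a version of the Lipschitz approximation of Almgren \cite{Almgren} and Brakke \cite{Brakke} whose error is an arbitrarily small fraction of the tilt, up to the failure of translation invariance. The covering argument is of the kind used in \cite{CP}. Section \ref{sec:nc} shows that the excess with respect to several nearly parallel geodesics cannot concentrate. It uses a relative entropy computation in the spirit of \cite{FHLS}, and the idea of Allard's strong constancy lemma \cite{Allard86}. In Section \ref{sec:bu} we perform successive blow-ups off finer and finer configurations, as in \cite{Wic}. The excess with respect to the best $K$ geodesics, suitably normalized, turns out to be convex as a function of the logarithm of the scale. An induction on $K$ then bounds the number of scales at which anything can happen. Section \ref{sec:net} constructs the net.

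Section \ref{sec:finite} contains two lemmas on nets, proved by Kurdyka's curve selection argument \cite{Kurdyka}. Section \ref{sec:ends} treats the ends, where we do not attempt any description of the varifold. We use instead that whatever lies far away pulls neighboring rays \emph{towards} each other. By the second lemma, the compact part cannot balance forces of this sign, so these forces are controlled by $\delta$. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Section \ref{sec:remarks} contains some remarks.

\section{Notation and main results}\label{sec:results}

\subsection{General notation and varifolds}
We fix $1\le k<n$, set $m=n-k+1$, and write $X=(x,y)\in\R^m\times\R^{k-1}$. Open and closed balls are denoted by $U_r(X)$ and $B_r(X)$, and $\iota_{X,r}(X')=(X'-X)/r$. All varifolds $V$ are integral, with generalized mean curvature $h\in L^2_{\rm loc}(\|V\|)$. We identify the tangent plane $S$ with the orthogonal projection onto it. We freely use Allard's monotonicity formula and compactness theorem \cite{Allard}, Brakke's theorem that $h\perp S$ almost everywhere \cite[5.8]{Brakke}, and the fact that a stationary integral $1$-varifold is a locally finite network of segments \cite{AA}. The space of unordered $Q$-tuples is $\mathcal A_Q$, with metric $\mathcal G$; see \cite{DS}. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$.

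\subsection{Brakke flows with forcing}
We use the setting of \cite{KT,ST}. Let $V_t$ be $k$-varifolds in $U\subset\R^n$, and let $u(\cdot,t)$ be vector fields, for $T_0<t<T$. We assume:
\begin{itemize}
\item[(A1)] for a.e.\ $t$, $V_t$ is integral with generalized mean curvature $h$, and $\iint|h|^2d\|V_t\|dt$ is locally finite;
\item[(A2)] $\|V_t\|(B_r(X))\le\Lambda r^k$ whenever $B_r(X)\subset U$;
\item[(A3)] $\int\big(\int|u|^pd\|V_t\|\big)^{q/p}dt<\infty$, where $p\ge2$ and $\alpha:=1-\frac kp-\frac2q\in(0,1)$;
\item[(A4)] for $t_1<t_2$ and every nonnegative $C^1$ function $f$ with compact support in space,
\[
\int f\,d\|V_t\|\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int(\nabla f-fh)\cdot(h+S^\perp u)+\partial_tf\,d\|V_t\|\,dt .
\]
\end{itemize}
For an unforced flow, (A2) holds locally after the initial time by Huisken's formula. The Gaussian density is denoted by $\Theta(X,t)$.

\subsection{The main theorems}

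\begin{theorem}\label{thm:main}
There is a finite set $\mathcal S=\mathcal S(n,k,\Lambda)$ with the following property. Assume (A1)--(A4) and let $t_0\in(T_0,T]$. Then there is a set $\mathcal N_{t_0}\subset U$, with $\dim_{\mathcal H}\mathcal N_{t_0}\le k-2$ if $k\ge2$ and $\mathcal N_{t_0}=\emptyset$ if $k=1$, such that for all $X\in U\setminus\mathcal N_{t_0}$ the limit
\[
\lim_{t\uparrow t_0}\big\|(\iota_{X,\sqrt{t_0-t}})_\sharp V_t\big\|
\]
exists in the sense of Radon measures and is invariant along a $(k-1)$-dimensional subspace, and $\Theta(X,t_0)\in\mathcal S$.
\end{theorem}

The limit determines every tangent flow at $(X,t_0)$ at all negative times. To state the inequality behind Theorem \ref{thm:main}, set
\[
\Phi(x)=e^{-|x|^2/4},\qquad \ee^2=\sum_{i>m}|S^\perp e_i|^2+|h-S^\perp\nabla\log\Phi|^2 .
\]
The function $\ee$ vanishes on products of a one-dimensional shrinker with $\R^{k-1}$.

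\begin{theorem}\label{thm:loj}
Given $n,k,\Lambda$, there are a finite set $\mathcal S$ and $\kappa\in(0,1)$ with the following property. Let $0<\delta<\kappa$ and $R=4|\log\delta|^{1/2}$. Let $V$ be an integral $k$-varifold in $U_R$ with $\|V\|(B_r(X))\le\Lambda r^k$ for all balls in $U_R$, and suppose that
\begin{equation}\label{e:hyp}
\int_{U_R}\ee^2\,e^{-\frac{11}{10}\frac{|X|^2}4}\dV\le\delta^2 .
\end{equation}
Then $\mathcal F(V):=(4\pi)^{-k/2}\int_{U_R}e^{-|X|^2/4}\dV$ satisfies
\[
\dist(\mathcal F(V),\mathcal S)\le\delta\,|\log\delta|^{-1-\kappa}.
\]
\end{theorem}

The case $k=1$ of Theorem \ref{thm:loj} follows from the case $k=2$ applied to $V\times\R$. We therefore assume $k\ge2$ until Section \ref{sec:main}.

\subsection{Two consequences of the first variation formula}
Choose measurably a unit vector $\tau\in S\cap(\R^m\times\{0\})$. For $v\in\R^m$ let $v^\perp=v-(v\cdot\tau)\tau$, so that $|S^\perp v|\le|v^\perp|$. The plane $S'=S\cap\tau^\perp$ satisfies $\sum_{i\le m}|S'e_i|^2=\sum_{i>m}|S^\perp e_i|^2\le\ee^2$. Hence $|\Div_Sv-\tau\cdot D_\tau v|\le|Dv|\ee^2$ for vector fields $v(x)\in\R^m$. Also, the coarea factor of $y$ on $S$ lies between $1-\ee^2$ and $1$.

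Let $\mu=\Phi\|V\|$. For a.e.\ $y$, let $\mu^y$ be $\Phi$ times the length measure, with multiplicity, of the slice of $V$ by $\R^m\times\{y\}$. For a function $\Psi(x,\tau)$ we write $\mu^y(\Psi)=\int\Psi\,d\mu^y$ and $\mu_\chi(\Psi)=\int\chi(y)\Psi\,d\mu$. A \emph{window} is a function $\chi\in C^\infty_c(\R^{k-1})$ which is radially nonincreasing about some point, is a positive constant near that point, and satisfies $|\nabla\chi|^2\le C\chi$. A \emph{geodesic} is an oriented geodesic of $\Phi^2dx^2$. In Euclidean arclength, its equation is $(\Phi\dot\gamma)'=\nabla\Phi$.

Let $v(x)\in\R^m$, $Y(y)\in\R^{k-1}$, $f(x)$ and $\chi(y)\ge0$ be of class $C^1_c$. Testing the first variation with $\chi\Phi v$ and with $f\Phi Y$, and using $h\perp S$ and $v\cdot\nabla\chi=Y\cdot\nabla(f\Phi)=0$, we obtain
\begin{align}
\Big|\int\chi\,(\tau\cdot D_\tau v+v\cdot\nabla\log\Phi)\,d\mu\Big|&\le\int\chi|Dv|\ee^2+(\chi+|\nabla\chi|)\,\ee\,|v^\perp|\,d\mu,\label{e:B1}\\
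\Big|\int f\,\Div Y\,d\mu\Big|&\le\int|f|(|Y|+|DY|)\ee^2+|Y|\,\ee\,|\nabla^\perp f|\,d\mu.\label{e:B2}
\end{align}
Inequality \eqref{e:B2} will be combined with the following standard fact.

\begin{lemma}\label{l:const}
Let $B\Subset B'$ be open balls in $\R^{k-1}$, and let $\nu$ be a signed measure with $|\int\Div Y\,d\nu|\le\eps\|Y\|_{C^1}$ for all $Y\in C^1_c(B')$. Then there is $c\in\R$ such that $|\int\chi\,d\nu-c\int\chi|\le C_\chi\eps$ for all $\chi\in C_c^\infty(B)$. Moreover, the density $\nu^{ac}$ of the absolutely continuous part satisfies $|\{y\in B:|\nu^{ac}-c|>t\}|\le C\eps/t$ for all $t>0$.
\end{lemma}

\begin{proof}
By mollification, we may assume that $\nu$ is smooth and that $\nabla\nu=\Div A+b$ with $\|A\|_{L^1}+\|b\|_{L^1}\le C\eps$. Let $w=\Delta^{-1}\Div(\Div(\zeta A)+\zeta b)$, where $\zeta$ is a cut-off equal to $1$ near $\overline B$. By the Calder\'on--Zygmund theorem, $w$ is $O(\eps)$ in weak $L^1(B)$. It is also $O(\eps)$ as a distribution. Near $\overline B$, the function $\nu-w$ is harmonic and its gradient is $O(\eps)$ as a distribution. So it is within $C\eps$ of a constant on $B$.
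\end{proof}

\section{A substitute for the no-hole property}\label{sec:holes}

Write $s=|x|$, $\theta=x/|x|$, $\pi(X)=(s,y)\in\R^k$ and $\ta=|\theta^\perp|$. Thus $\ta$ is the sine of the angle between the slice and the radial direction. We say that a point lies \emph{over} $A\subset\R^k$ if it belongs to $\pi^{-1}(A)$. The main features of the next proposition are that $\eps$ is arbitrarily small and that the same set $\Omega'$ appears on both sides of \eqref{e:holes}.

\begin{proposition}\label{p:holes}
Given $\Lambda\ge1$ and $\lambda\in(0,1)$ there is $\eta_0>0$, and given also $\eps\in(0,1)$ there is $\eta>0$, with the following property. Let $\Omega\subset(2,\infty)\times\R^{k-1}$ be bounded and convex, and let $\Omega^+=\bigcup_{b\in\Omega}B_1(b)$. Let $V$ be an integral varifold in a neighborhood of $\pi^{-1}(\Omega^+)$, and let $\ee$ be any function with $\sum_{i>m}|S^\perp e_i|^2\le\ee^2$ and $|h|\le\Lambda+\ee$. Suppose that, for all $b\in\Omega$,
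\[
\|V\|(\pi^{-1}B_1(b))\le\Lambda,\qquad\int_{\pi^{-1}B_1(b)}(\ta^2+\ee^2)\dV\le\eta .
\]
Then there are an integer $Q\ge0$, a Borel set $G\subset\Omega$ and a map $u:G\to\mathcal A_Q(\mathbb S^{m-1})$, all independent of $\eps$, with the following properties.
\begin{itemize}
\item[(i)] Over $G$, $V$ is the varifold of the graph $\{(s\theta,y):\theta\in u(s,y)\}$, and $\ta\le\lambda$. If $b,b'\in G$ and $|b-b'|\le\eta_0$, then $s\,\mathcal G(u(b),u(b'))\le\lambda|b-b'|$. If $X$ is on the graph and $r\le\eta_0$, then $\|V\|(B_r(X))\ge c(k)r^k$.
\item[(ii)] Let $\beta$ be the restriction to $\Omega\setminus G$ of the sum of $\pi_\sharp\|V\|$ and Lebesgue measure. If $\Omega'\subset\Omega$ is the product of an interval and a ball, both of radius at least $\eps$, then
\begin{equation}\label{e:holes}
\beta(\Omega')\le\eps\,\|V\|\big(\pi^{-1}(\Omega')\cap\{\ta>\eta_0\}\big)+\eta^{-1}\int_{\pi^{-1}(\Omega^+)}\ee^2\dV .
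\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
We use compactness in the following form. Consider a sequence of such varifolds and of balls $B_{r_j}(b_j)$, with $r_j\to0$, over which the mass and the integral of $\ee^2$ are $O(r_j^k)$. After dilation by $1/r_j$ we have $\int|h|\to0$. By Besicovitch's theorem and the monotonicity formula, a lower density bound holds outside a set of vanishing measure. Hence, over any smaller concentric ball, all but a vanishing part of the mass lies in a bounded number of unit balls. Group together the balls which remain at bounded distance. Move each group by isometries under which $\pi$ converges to the linear projection $\R^k\times\R^{m-1}\to\R^k$, pass to the limit, and add the results. This produces a stationary integral varifold in a straight cylinder, with no loss of mass.

We choose constants $\eta_1\gg\eta_2\gg\eta_0$ depending on $\Lambda$ and $\lambda$, and set
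\[
\mathsf e(b,r)=r^{-k}\int_{\pi^{-1}B_r(b)}(\ta^2+\ee^2)\dV,\qquad G=\{b\in\Omega:\mathsf e(b,r)\le\eta_1\text{ for all }r\le1\}.
\]

\step{Step 1: proof of (i).} Suppose that $r\le\eta_1$, that $\mathsf e(b,r)\le\eta_1$, and that the mass over $B_r(b)$ is at most $4\Lambda r^k$. If $\eta_1$ is small, compactness and the constancy theorem show that over $B_{3r/4}(b)$ the varifold is as close as we like, at scale $r$, to a sum of $Q(b,r)$ discs on each of which $\theta$ is constant. Let $u(b,r)$ be the tuple of these constants.

The first variation formula for the fields $f(\pi)\nabla\pi_i$ shows that the derivatives of $\pi_\sharp\|V\|$ are $O(\sqrt\eta)$ as distributions. Thus, for small $\eta$, the mass over $B_{\eta_1}(b)$ is at most $2\Lambda\eta_1^k$. Comparing overlapping balls, we see that $Q=Q(b,\eta_1)$ does not depend on $b$. By the same comparison, the mass bound and the identity $Q(b,r)=Q$ persist as $r$ decreases, as long as $\mathsf e(b,r)\le\eta_1$. For $b\in G$ the comparison also shows that $u(b,r)$ converges as $r\to0$, and that the limit $u(b)$ has the last two properties in (i).

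At $\|V\|$-a.e.\ point over $G$ we have $\ta^2+\ee^2\le C\eta_1$, and the point occurs in $u(b)$ with at least its multiplicity. By differentiation of $\pi_\sharp\|V\|$, the multiplicities over a.e.\ $b\in G$ add up to $Q$. This proves (i).

\step{Step 2: exact networks.} Let $W$ be a stationary integral $1$-varifold in $\{|s|<50\}\times\R^{m-1}$, with mass at most $C$ and $\int\ta^2\le C\eta_2$. Here $\ta$ is the sine of the angle with the $s$-axis. Let $\vartheta$ be the multiplicity, let $e$ be a unit vector of $\R^{m-1}$, and let $\psi(s)$ be a cut-off equal to $1$ on $[-10,10]$. Testing with approximations of $\psi(s)1_{\{z\cdot e>c\}}e$ gives, for a.e.\ $c$,
\[
\sum_{\{z\cdot e=c\}}\psi\,\vartheta\,|\tau\cdot e|\le\int|\psi'||\tau\cdot e|\,d\|W\|\le C\sqrt{\eta_2}.
\]
Since $\vartheta\ge1$, we get $\ta\le C\sqrt{\eta_2}$ on $\{|s|<10\}$. The flux $\sum\vartheta\sqrt{1-\ta^2}$ through $\{s=c\}$ does not depend on $c$. Hence, for $|c|<10$, neither does the integer $\sum\vartheta$, and neither does $\sum\vartheta(1-\sqrt{1-\ta^2})$.

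\step{Step 3: proof of (ii).} For $b\in\Omega'\setminus G$, let $r=r_b$ be the largest radius with $\mathsf e(b,r)\ge\eta_2$. Then $r^k\le\eta/\eta_2$, and by Step 1 the mass over $B_{100r}(b)$ is at most $Cr^k$. For $b'\in B_{5r}(b)\cap\Omega\setminus G$, the largest $r'$ with $\mathsf e(b',r')\ge\eta_1$ is less than $r$, and the mass over $B_{5r'}(b')$ is at most $Cr'^k$. Vitali's lemma therefore gives
\begin{equation}\label{e:vit}
\beta(B_{5r}(b))\le C\eta_1^{-1}\int_{\pi^{-1}B_{6r}(b)}\big(1_{\{\ta^2>\eta_1/C\}}+\ee^2\big)\dV\le C\eta_1^{-1}r^k .
\end{equation}
We claim that there is $\eps'>0$ such that, if $r\le\eps'$ and $\int_{\pi^{-1}B_{100r}(b)}\ee^2\le\eps'r^k$, then
\begin{equation}\label{e:vit2}
\beta(B_{5r}(b))\le\eps\|V\|\big(\pi^{-1}(B_r(b)\cap\Omega')\cap\{\ta>\eta_0\}\big).
\end{equation}
Otherwise, pass to the limit along counterexamples with $\eps'\to0$. The limit is $W\times\R^{k-1}$, with $W$ as in Step 2. Since $\ta^2\le C\eta_2\ll\eta_1$ in the limit, \eqref{e:vit} shows that the left side of \eqref{e:vit2} is $o(r^k)$. Since $\mathsf e(b,r)\ge\eta_2$, Step 2 shows that the limit has a sheet with $\ta>2\eta_0$ over almost every point of the unit ball. The set $B_r(b)\cap\Omega'$ contains a ball of radius $r/4$, so the right side of \eqref{e:vit2} is at least $c\,\eps r^k$. This proves the claim.

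Choose disjoint balls $B_{r_b}(b)$ whose fivefold enlargements cover $\Omega'\setminus G$. Sum \eqref{e:vit2} over the balls to which the claim applies. For the others, the maximal inequality gives $\sum r_b^k\le C\eps'^{-1}\int\ee^2$, and we use \eqref{e:vit}.
\end{proof}

\section{Non-concentration estimates}\label{sec:nc}

In Sections \ref{sec:nc}--\ref{sec:net} we fix $R_0\ge1$, and constants depend on $n,\Lambda,R_0$. We consider varifolds in $\mathcal U=\{|x|<R_0+4,\ |y|<10k\}$ with $\|V\|(B_r(X))\le\Lambda r^k$ and $\int_{\mathcal U}\ee^2\dV\le c(k)\delta^2$. A point $y_0\in[0,1)^{k-1}$ is \emph{good} if
\begin{equation}\label{e:good}
\int_{\mathcal U\cap\{|y-y_0|<r\}}\ee^2\dV\le\delta^2r^{k-1}\qquad\text{for all }r>0 .
\end{equation}
We choose $c(k)$ so that the good points have measure at least $9/10$.

\subsection{Blow-up sequences}
A \emph{blow-up sequence} consists of such $V_j$ and $\delta_j$, good points $y_j$, points $x_j\in B_{R_0+2}$ and radii $r_j\to0$, subject to two conditions: $\hd_j^2:=\delta_j^2/r_j\to0$, and the dilations of $V_j$ by $1/r_j$ about $(x_j,y_j)$ converge to a cone. By \eqref{e:good}, this cone is stationary, integral and invariant in $y$. So it is the product of $\R^{k-1}$ with finitely many rays, of total multiplicity $Q\le Q_0(k,\Lambda)$.

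We work with the dilated varifolds, drop the index $j$, and pass to subsequences without comment. The weight $\Phi$ is dilated and divided by $\Phi(x_j)$, so that $\Phi\to1$ smoothly. The function $\ee$ is composed with the dilation. Then \eqref{e:B1} and \eqref{e:B2} still hold, and $\int\ee^2\dV\le C\hd^2$ on bounded sets. We orient $\tau$ so that $\tau\cdot x\ge0$. All estimates take place over a set $J\times B$, where $J\subset(0,\infty)$ is a compact interval containing $[1,2]$ and $B$ is a ball about $0$. Constants may depend on $J$, on $B$ and on the sequence, but not on $j$.

After a fixed dilation, Proposition \ref{p:holes} applies to $J\times B$ for any $\lambda$ and $\eps$, once $j$ is large. By part (i), the graph of $u$ converges uniformly to the cone. So $u$ splits into Lipschitz multi-valued maps, one for each ray. Extend them to $J\times B$ with Lipschitz constant $C\lambda$, preserving uniform convergence \cite[Theorem 1.7]{DS}. For each $y$, the graph of $u(\cdot,y)$ consists of $Q$ Lipschitz curves $\gamma^y_1,\dots,\gamma^y_Q$ which cross $\{s\in J\}$ outwards. We take $\lambda$ so small that they make angles less than $1/100$ with the rays.

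From now on, $\beta$ also includes the measure $\pi_\sharp(\ee^2\|V\|)$. By the coarea formula, if $|f(x,y,\tau)|\le\chi(y)1_J(s)$, then
\begin{equation}\label{e:curves}
\Big|\int f\dV-\int\sum_a\int_{\gamma^y_a}f\,d\mathcal H^1\,dy\Big|\le C\int_{\{s\in J\}}\chi\,d\beta .
\end{equation}
For a function $F=F_0(x)+v(x)\cdot\tau$, affine in $\tau$, the derivative along geodesics is
\[
\cX F=\tau\cdot\nabla F_0+\tau\cdot D_\tau v+v^\perp\cdot\nabla\log\Phi .
\]
If $F$ is supported in $\{s\in J\}$ and $\chi$ is a window, then
\begin{equation}\label{e:kin}
\Big|\int\chi\,\cX F\dV\Big|\le C\,(\Lip F_0+\Lip\,v)\int_{\{s\in J\}}\chi\,d\beta+C\hd\Big(\int\chi|v^\perp|^2\dV\Big)^{1/2}.
\end{equation}
Indeed, $\tau\cdot\nabla F_0$ integrates to zero on each curve, and the other terms are estimated by \eqref{e:B1} for the field $v/\Phi$.

\subsection{Frames}
For a geodesic $\ell$, let $x-\sz_\ell(x)$ be the point of $\ell$ nearest to $x$, and let $\st_\ell(x)$ be the unit tangent of $\ell$ at that point. Set $\pp_\ell=\tau-\st_\ell$. These functions are smooth in $(x,\ell)$, uniformly on bounded sets. Note that $|\pp_\ell|^2=2-2\tau\cdot\st_\ell$ is affine in $\tau$. We have
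\begin{equation}\label{e:flow}
|\cX\sz_\ell-\pp_\ell-\tfrac12|\pp_\ell|^2\st_\ell|+|\cX\pp_\ell|\le o(1)\,(|\sz_\ell|+|\pp_\ell|),
\end{equation}
because both expressions on the left vanish on the tangent lift of $\ell$, and vanish identically when $\Phi\equiv1$.

\begin{definition}
A \emph{frame} is a sequence of $K$-tuples of distinct geodesics $\ell_1,\dots,\ell_K$ with two properties. First, each $\ell_i$ converges to the oriented line of a ray of the cone, and every ray occurs. Second, let $g_{il}$ be the $C^1$ distance between $\ell_i$ and $\ell_l$ in $B_2$, and let $d_i(x)$ be the distance from the outgoing half of $\ell_i$. Then, for every $J$, we have $g_{il}\le C(d_i+d_l)$ on $\{s\in J\}$.
\end{definition}

Given a frame, we write $\sz_i,\st_i,\pp_i$ for the functions above, and set
\[
g=\min_{i\ne l}g_{il},\quad d=\min_id_i,\quad\cD_i=|\sz_i|^2+|\pp_i|^2,\quad\cD=\min_i\cD_i,\quad D=\int_{\{1<s<2,\,|y|<1\}}\cD\dV .
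\]
The definition gives $d_i^2\le C\cD_i$ and $\cD_i\le C(\cD+d_i^2)$. Let $\varsigma\ge0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Let $\{\lambda_i\}$ be the partition of unity with $\lambda_i$ proportional to $\prod_{l\ne i}\varsigma(d_i/d_l)$. On the support of $\lambda_i$ we have $d_i\le2d$ and $\cD_i\asymp\cD$. Where the supports of $\lambda_i$ and $\lambda_l$ meet, $g_{il}\le Cd$. Moreover,
\begin{equation}\label{e:lambda}
|\nabla\lambda_i|\le Cd^{-1}1_{\rm gap},\qquad|\tau\cdot\nabla\lambda_i|\le Cd^{-1}\sqrt{\cD}\,1_{\rm gap},\qquad\text{where }{\rm gap}=\{d\ge g/C\}.
\end{equation}
Since $\sum\nabla\lambda_i=0$, the field $\sum\lambda_i\st_i$ is uniformly Lipschitz. Likewise, let $F_i$ be one of $|\sz_i|^2$, $\sz_i\cdot\pp_i$, $|\pp_i|^2$, and let $F=\sum\lambda_iF_i=F_0+v\cdot\tau$. Where the supports of $\lambda_i$ and $\lambda_l$ meet, $|F_i-F_l|\le Cd\sqrt\cD$. Therefore
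\begin{equation}\label{e:quad}
\Lip F_0+\Lip\,v\le C,\qquad|v^\perp|\le C\sqrt\cD,\qquad\Big|\cX F-\sum\lambda_i\cX F_i\Big|\le C\,\cD\,1_{\rm gap}.
\end{equation}

\begin{proposition}\label{p:doubling}
For every frame and every $\eps>0$,
\begin{equation}\label{e:doubling}
\int_{\pi^{-1}(J\times B)}\cD\dV\le C(D+\hd^2),\qquad\beta(J\times B)\le\eps D+C_\eps\hd^2
\end{equation}
when $j$ is large. Moreover, for each curve $\gamma=\gamma^y_a$ there is an index $i$ with
\begin{equation}\label{e:follow}
\sup_\gamma d_i^2+\int_\gamma\cD_i\le C\int_\gamma\cD .
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi$ be a window equal to $1$ on $B\cup B_1$, and let $D(J)=\int_{\{s\in J\}}\chi\cD\dV$. The geodesics are asymptotically radial, so $\cD\ge c$ on $\{\ta>\eta_0\}$. Applying \eqref{e:holes} to the superlevel sets of $\chi$, we get
\begin{equation}\label{e:beta}
\int_{\{s\in J\}}\chi\,d\beta\le\eps D(J)+C_\eps\hd^2 .
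\end{equation}

\step{Step 1: propagation in $s$.} Let $F=\sum\lambda_i\cD_i\asymp\cD$. By \eqref{e:flow} and \eqref{e:quad}, $|\cX F|\le CF$. Let $J_0=[\frac54,\frac74]$. Choose $\psi(s)$ vanishing at the ends of $J$, with $\psi'\ge1+2C|\psi|$ on $J\setminus J_0$. Over $G$ we have $\tau\cdot\nabla s\ge\frac12$, and hence $\cX(\psi F)\ge F/2$ there when $s\notin J_0$. Now \eqref{e:kin} and \eqref{e:beta} give
\begin{equation}\label{e:gron}
D(J)\le C\big(D(J_0)+\hd^2\big).
\end{equation}

\step{Step 2: propagation in $y$.} Let $\varphi_i(x)$ be the $\Phi$-weighted arclength parameter of the point of $\ell_i$ nearest to $x$. By the geodesic equation, $\nabla\varphi_i=\Phi\st_i+O(d_i^2)$. If $\ell_i$ and $\ell_l$ converge to the same ray, then $\varphi_i-\varphi_l$ has gradient $O(g_{il})$, and its derivative along $\ell_i$ is $O(g_{il}^2)$.

For each ray, fix the additive constants along a minimal spanning tree for the distances $g_{il}$, so that $\varphi_i-\varphi_l$ vanishes at a point of $\ell_i\cap B_2$ for each edge $il$. The tree path between any $i$ and $l$ only has edges of length at most $g_{il}$. Thus, near the cone, $|\varphi_i-\varphi_l|\le Cd^2$ where the supports of $\lambda_i$ and $\lambda_l$ meet. We also arrange that $\varphi=\sum\lambda_i\varphi_i$ converges to $s$ on the cone. By \eqref{e:lambda}, near the cone,
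\[
|\nabla\varphi-\Phi\tau|\le C\sqrt\cD,\qquad\tau\cdot\nabla\varphi=\Phi\Big(1-\tfrac12\sum\lambda_i|\pp_i|^2\Big)+O(d\sqrt\cD).
\]
Let $\psi\ge0$ be smooth and supported in the interior of $J$. Set $f=\psi(\varphi)(1+C_1\sum\lambda_i|\sz_i|^2)$, cut off outside a small fixed neighborhood of the cone. Then $|\nabla^\perp f|\le C\sqrt\cD$. If $C_1$ is large, then
\[
f\Phi-\psi(\varphi)\,\tau\cdot\nabla\varphi\asymp\psi(\varphi)\cD
\]
near the cone. On each curve, $\psi(\varphi)\tau\cdot\nabla\varphi$ has integral $\int\psi$. So \eqref{e:curves} gives
\begin{equation}\label{e:nu}
\nu:=y_\sharp(f\mu)-Q\Big(\int\psi\Big)dy=\nu^++\nu',\qquad\nu^+\asymp y_\sharp\big(1_G(\pi)\psi(\varphi)\cD\|V\|\big),\quad|\nu'|\le Cy_\sharp(1_J\beta).
\end{equation}
Take $\psi$ supported in $(1,2)$ and equal to $1$ near $J_0$. Let $\chi_0$ be a window centered at $0$, supported in $U_1$, with $\int\chi_0=\int\chi$. The radial field $Y$ with $\Div Y=\chi-\chi_0$ satisfies $|Y|\le C\chi$. By \eqref{e:B2} and \eqref{e:nu},
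\[
D(J_0)\le CD+C\int_{\{s\in J\}}\chi\,d\beta+C\hd\sqrt{D(J)}+C\hd^2 .
\]
Together with \eqref{e:beta} and \eqref{e:gron}, this proves \eqref{e:doubling}.

Finally, choose a point of $\gamma$ and an index $i$ such that $d_i^2\le C\int_\gamma\cD$ at that point. Since $|\tau\cdot\nabla d_i|\le C\sqrt{\cD_i}\le C(\sqrt\cD+d_i)$, Gronwall's lemma gives \eqref{e:follow}.
\end{proof}

\begin{proposition}\label{p:nc}
Suppose that $\hd^2=o(D)$ and $D=o(g^2)$. Then $\beta(J\times B)=o(D)$. Over $J\times B$, the integral of $\cD$ is $o(D)$ on each of the following sets: $\{\ta>\lambda\}$, for fixed $\lambda>0$; $\{y\in Z_j\}$, if $|Z_j|\to0$; and the gap. Moreover,
\begin{equation}\label{e:poinc}
\int_B\int_B\int_J\mathcal G\big(u(s,y),u(s,y')\big)^2\,ds\,dy\,dy'=o(D).
\end{equation}
\end{proposition}

\begin{proof}
The bound on $\beta$ follows from \eqref{e:doubling}. So does the bound on $\{\ta>\lambda\}$, because $\lambda$ is arbitrary in Proposition \ref{p:holes}. We have $|\partial_yu|\le C\ee$ over $G$, and $u$ is Lipschitz. So Poincar\'e's inequality gives \eqref{e:poinc}.

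By \eqref{e:B2} and \eqref{e:doubling}, Lemma \ref{l:const} applies to $\nu/D$ with $\eps=o(1)$, for any $\psi$. Also $|\nu'|=o(D)$. Thus the nonnegative measures $\nu^+/D$ converge weakly to a constant $c$, and their absolutely continuous parts converge to $c$ in measure. The negative part of $\nu^+/D-c$ tends to zero by dominated convergence, and hence so does the positive part. This gives the bound on $\{y\in Z_j\}$. By \eqref{e:follow}, the set of $y$ for which some curve meets the gap has measure at most $CD/g^2\to0$. The bound on the gap follows.
\end{proof}

\section{Blow-up and the number of bad scales}\label{sec:bu}

Let $y_0$ be good and $x_0\in B_{R_0+2}$. Orient $\tau$ away from $x_0$. For small $r$ let $A_r=\{r<|x-x_0|<2r,\ |y-y_0|<r\}$, and define
\[
E_K(r)=\min_{\ell_1,\dots,\ell_K}r^{-k}\int_{A_r}\min_i\big(|\pp_{\ell_i}|^2+r^{-2}|\sz_{\ell_i}|^2\big)\dV .
\]
The minimum is taken over the geodesic arcs which cross a small fixed ball about $x_0$ and meet $B_{10r}(x_0)$. Along a blow-up sequence we write $E_K(t)$ for $E_K(tr_j)$.

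We call $K$ \emph{sharp} if there are minimizers for $E_K(1)$ which form a frame with $D=E_K(1)=o(g^2)$ and $\liminf\int_{A_1}\lambda_i\dV>0$ for each $i$. If $Q>0$, the number of rays of the cone is sharp.

\begin{proposition}\label{p:blow}
Let $K$ be sharp and $\hd^2=o(E_K(1))$. Then, along a subsequence,
\[
t\,E_K(t)/E_K(1)\to c_2t+c_1+c_0/t\qquad\text{for all }t>0,
\]
where $c_0,c_2\ge0$ are not both zero. If $c_0c_2=0$, there is a sharp $K'\in(K,Q]$. In that case, for $K\le\bar K<K'$, the function $tE_{\bar K}(t)/E_{\bar K}(1)$ converges to $t$ or to $1/t$.
\end{proposition}

\begin{proof}
\step{Step 1: conservation laws.} By \eqref{e:follow} and \eqref{e:poinc}, for $y$ outside a set of vanishing measure each curve stays within $o(g)$ of one $\ell_i$, and the number $Q_i$ of curves following $\ell_i$ does not depend on $y$. Thus $\pi_\sharp(\lambda_i\|V\|)\to Q_i\,ds\,dy$, and $Q_i\ge1$. Push forward by $\pi$ the measures whose densities with respect to $\|V\|$ are
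\[
\frac{\lambda_i\sz_i}{\sqrt D},\qquad\frac{\lambda_i\pp_i}{\sqrt D},\qquad\frac{\sum\lambda_i|\sz_i|^2}D,\qquad\frac{\sum\lambda_i\sz_i\cdot\pp_i}D,\qquad\frac{\sum\lambda_i|\pp_i|^2}D .
\]
By \eqref{e:doubling}, they converge on $(0,\infty)\times\R^{k-1}$. Call the limits $Z_i,P_i,I,N,\mathcal E$. We claim that
\[
\partial_sZ_i=P_i,\qquad\partial_sP_i=0,\qquad\partial_sI=2N,\qquad\partial_sN=\mathcal E,\qquad\partial_s\mathcal E=0 .
\]
To see this, apply \eqref{e:kin} to the product of each numerator with a test function $\psi(s)$, and use \eqref{e:flow}. For the three quadratic expressions all errors are $o(D)$, by \eqref{e:quad} and Proposition \ref{p:nc}. The two linear expressions have Lipschitz constants at most $C/g$. For them the errors, including the terms containing $\tau\cdot\nabla\lambda_i$, are at most $o(D)/g+C\hd+o(\sqrt D)=o(\sqrt D)$. This proves the claim.

By \eqref{e:B2}, $Z_i$ and $I$ do not depend on $y$. Therefore $Z_i$ is an affine function of $s$, and
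\[
\mathcal E=a_2,\qquad N=a_2s+a_1,\qquad I=a_2s^2+2a_1s+a_0 .
\]
Here $a_0=I-2sN+s^2\mathcal E$ is the limit density of $\sum\lambda_i|\sz_i-s\pp_i|^2/D$. In particular $a_0,a_2\ge0$, and $a_1^2\le a_0a_2$ by the Cauchy--Schwarz inequality.

\step{Step 2: the limit of $E_K$.} A minimizer for $E_K(t)$ has cost $O(D)$. So it contains exactly one geodesic within $C\sqrt D$ of each $\ell_i$. The normal displacement of such a geodesic from $\ell_i$, divided by $\sqrt D$, converges to an affine function $w_i(s)$, and all affine normal functions arise in this way. The gap is negligible, so $E_K(t)/D$ converges to the minimum over the $w_i$ of
\[
|B^{k-1}_1|\fint_t^{2t}\Big(\mathcal E+t^{-2}I+\sum_i\big[Q_i|w_i'|^2-2Z_i'\cdot w_i'+t^{-2}(Q_i|w_i|^2-2Z_i\cdot w_i)\big]\Big)ds .
\]
The minimum is attained only at $w_i=Z_i/Q_i$. The frame is a minimizer for $t=1$, so $Z_i=0$. Hence the limit is $|B_1^{k-1}|(\frac{10}3a_2+3a_1/t+a_0/t^2)$. It equals $1$ at $t=1$, and the first assertion follows.

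\step{Step 3: splitting.} Suppose that $a_2=0$, or that $a_0=0$. Then the integral of $\sum\lambda_i|\pp_i|^2$, respectively of $\sum\lambda_i|\sz_i-s\pp_i|^2$, is $o(D)$. So the following holds for $y$ outside a set of vanishing measure. Along each curve $\gamma^y_a$, if $\ell_i$ is the geodesic which it follows, $\sz_i/\sqrt D$ is within $o(1)$ in $H^1$ of a function $w_a(s)$ which is constant, respectively linear. By \eqref{e:poinc} and \eqref{e:doubling}, we can use the same $Q$ pairs $(i,w_a)$ for all these $y$ and all $j$.

Let $K'$ be the number of distinct pairs. Since $Z_i=0$ for all $i$ and $I\neq0$, we have $K'>K$. The corresponding $K'$ geodesics form a frame, because distinct constant or linear functions do not meet on $(0,\infty)$. Their mutual distances are at least $c\sqrt D$. Their excess density is at most $C(\cD+D)$, so by Proposition \ref{p:nc} its integral is $o(D)$ over each $J\times B$. Minimizers for $E_{K'}(1)$ are therefore within $o(\sqrt D)$ of this frame, and $K'$ is sharp.

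For $K\le\bar K<K'$, as in Step 2, $E_{\bar K}(t)/D$ converges to the least cost of approximating the $w_a$ by $\bar K$ affine functions distributed among the indices $i$. This cost is positive. By scaling, it is a multiple of $t^{-2}$ in the first case, and is independent of $t$ in the second.
\end{proof}

A \emph{momentum} along a unit speed Lipschitz curve $\gamma$ is a function $\sq$ with $\sq'=\nabla\Phi(\gamma)$. Thus $\gamma$ is a geodesic exactly when $\Phi\dot\gamma$ is a momentum. We write $|\gamma|$ for $\Phi$ times the length measure of $\gamma$, and $I_r(y)$ for the dyadic cube of side $r$ containing $y$.

\begin{definition}\label{d:reg}
Let $I\subset\R^{k-1}$ be a dyadic cube of side $r\le1$. The pair $(I,x)$ is \emph{regular with constant $C_0$} if there are a vector field $\st$ on $B_r(x)$ with $|\st|+r\,\Lip\,\st\le C_0$, and a function $e$ on $3I$ with $\fint_{3I}e\le C_0\delta^2$, such that the following holds for a.e.\ $y\in3I$. There are at most $Q_0$ unit speed curves $\gamma_a$ of finite length, with endpoints outside $B_r(x)$, and momenta $\sq_a$, such that $|\Phi\dot\gamma_a-\sq_a|\le\Phi/10$ and
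\[
\Big|\mu^y-\sum_a|\gamma_a|\Big|(B_r(x))+\sum_a\int|\Phi\dot\gamma_a-\sq_a|^2+\int_{B_r(x)}\min_\pm|\tau\pm\st|^2d\mu^y\le e(y).
\]
\end{definition}

\begin{theorem}\label{thm:scales}
There are $C_0$ and $N_0$ with the following property. Let $y_0$ be good and $x_0\in B_{R_0+2}$. Then, for all but $N_0$ dyadic numbers $r\in[\delta^2,1]$, the pair $(I_r(y_0),x)$ is regular with constant $C_0$ whenever $2r\le|x-x_0|\le4r$.
\end{theorem}

\begin{proof}
Let $X_0=(x_0,y_0)$, and let $\omega$ be the measure $|S^\perp(X-X_0)|^2|X-X_0|^{-k-2}\|V\|$. By \eqref{e:good}, $r^{1-k}\int_{B_r(X_0)}|h|\dV\le C(r+\delta\sqrt r)$. So the monotonicity formula gives $\omega(B_1(X_0))\le C$.

Set $F_K(r)=\max\{H,\,rE_K(r)/\delta^2\}$. We claim that the following holds if $H$ is large enough. Let $1\le K\le Q_0+1$ and $H\delta^2\le r\le4^{-H}$. Suppose that
\begin{itemize}
\item[(a)] $\omega(\{2^{-H}r\le|X-X_0|\le2^Hr\})\le1/H$;
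\item[(b)] each of $F_1,\dots,F_{K-1}$ is monotone on the dyadic numbers in $[2^{-H}r,2^Hr]$.
\end{itemize}
Then
\begin{equation}\label{e:convex}
F_K(2r)+F_K(r/2)\ge2F_K(r).
\end{equation}
Moreover, if $K=Q_0+1$, the conclusion of the theorem holds at $r$ with $C_0=H^2$.

Suppose not. Counterexamples with $H\to\infty$ and a fixed $K$ form a blow-up sequence. Note that \eqref{e:convex} is trivial if $F_K(r)=H$. It also holds if $tE_K(t)/E_K(1)$ has a limit as in Proposition \ref{p:blow}, because $2+\frac12>2$. If $Q=0$, then by \eqref{e:holes} the mass over $J\times B$ is at most $C\hd^2$, and both conclusions hold. If $K$ is less than the number of rays, then $E_K(t)$ converges to a positive constant, and \eqref{e:convex} holds.

In the remaining case there is a sharp $K_0\le K$. Take it as large as possible among all subsequences.

Suppose first that $E_{K_0}(1)\le H\hd^2$. Then $F_K(r)=H$. To check regularity, take $J=[\frac12,6]$, the curves $\gamma^y_a$, and $\st=\sum\lambda_i\st_i$. Along a curve $\gamma$, with $i$ as in \eqref{e:follow}, we have $(\Phi\st_i(\gamma))'=\nabla\Phi(\gamma)+o(1)\sqrt{\cD_i}$. Let $\sq$ be the momentum which agrees with $\Phi\st_i$ at one point. Then $|\Phi\dot\gamma-\sq|\le\Phi/10$ and $\int|\Phi\dot\gamma-\sq|^2\le C\int_\gamma\cD$. By \eqref{e:curves} and \eqref{e:doubling}, after undoing the dilation, Definition \ref{d:reg} holds with $\fint e\le C(H+1)\delta^2\le H^2\delta^2$.

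Otherwise $\hd^2=o(E_{K_0}(1))$, and Proposition \ref{p:blow} applies. If $K_0=K$, then $K\le Q_0$ and \eqref{e:convex} holds. If $K_0<K$, then (b) forces $c_0c_2=0$. By the maximality of $K_0$ we have $K<K'\le Q_0$, and again \eqref{e:convex} holds. This contradiction proves the claim.

Fix $H$. Condition (a) and the restrictions on $r$ exclude a bounded number of dyadic scales. Suppose that, after a bounded number of scales has been removed, (a) and (b) hold for a given $K$ at all the remaining ones. These form a bounded number of intervals. On each interval $F_K$ is convex by \eqref{e:convex}, and hence it is monotone on each of two subintervals. Remove the $H$ scales nearest to each end of each subinterval. Then (b) holds for $K+1$ at the remaining scales. After $Q_0$ steps the theorem follows.
\end{proof}

\section{Approximation by a geodesic net}\label{sec:net}

Fix a small $\imath>0$, depending on $R_0$. A \emph{net} $\Gamma$ consists of a finite set of vertices $\cV\subset B_{R_0+3}$ and a finite family of geodesic arcs of Euclidean length at most $\imath$, each joining two distinct vertices. Repeated arcs are allowed. We set $\Gamma(\Psi)=\sum_{\rm arcs}\int\Psi(x,\tau)\Phi\,d\mathcal H^1$. The \emph{force} $\mathsf f_p\in\R^m$ is the gradient of the length $\Gamma(1)$ with respect to the vertex $p$.

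Fix a window $\chi$ centered at $0$, supported in $U_1$, with $\int\chi=1$. Given $y_0$, let $\chi_r(y)=r^{1-k}\chi((y-y_0)/r)$ and $\mu_r=\mu_{\chi_r}$.

\begin{theorem}\label{thm:net}
If $\delta$ is small, there are $y_0\in[0,1)^{k-1}$ and a net $\Gamma$ with at most $C$ vertices and arcs, such that the following holds for $0<R\le1$ and $\delta^3\le r\le R/100$.
\begin{itemize}
\item[(i)] If $\mathcal C\subset\cV\cap B_{R_0}$ has distance at least $R$ from $\cV\setminus\mathcal C$, then $|\sum_{p\in\mathcal C}\mathsf f_p|\le C\delta R^{-3/4}$.
\item[(ii)] If $\Psi(x,\tau)$ is Lipschitz, even in $\tau$, and supported in $B_{R_0}$ at distance at least $R$ from $\cV$, then $|\mu_r(\Psi)-\Gamma(\Psi)|\le C_R\,\delta\,\Lip\Psi$.
\item[(iii)] If $f\in C^2_c(U_{R_0})$, and $\nabla f$ is supported at distance at least $R$ from $\cV$, then
\[
|\mu_r(f)-\Gamma(f)|\le C_{R,f}\big(\delta^{4/3}+\delta\sup\nolimits_\Gamma|\nabla^\perp f|\big).
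\]
\end{itemize}
\end{theorem}

\begin{proof}
Let $r_0=C_2\delta^{4/3}$, where the large constant $C_2$ is chosen in Step 4. The constants in Steps 1, 2 and 4 do not depend on $C_2$.

\step{Step 1: vertices.} Let $y$ be good. For $x\in B_{R_0+2}$, let $r(x)$ be the largest dyadic $r\in[r_0,1]$ for which $(I_r(y),x)$ is regular, and let $r(x)=0$ if there is none. Choose points successively: $p_i$ minimizes $r(\cdot)$ among the points $x$ whose distance from $p_1,\dots,p_{i-1}$ exceeds $8\max\{r(x),r_0\}$. Then $|p_i-p_l|>8\max\{r(p_i),r(p_l),r_0\}$ for $i\ne l$. By Theorem \ref{thm:scales}, the distances from any $p_i$ to the other points lie in a bounded number $N$ of dyadic intervals.

Such a set has at most $C^N$ points. Indeed, it can be divided into $C$ parts of one eighth of its diameter, and in each part the same property holds with $N-1$. So the process ends with a set $\cP$ of bounded cardinality, and
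\begin{equation}\label{e:whitney}
\dist(x,\cP)\le8\max\{r(x),r_0\}\qquad\text{for all }x\in B_{R_0+2}.
\end{equation}
The set $\{x:r(x)=r\}$ depends on $y$ only through the cube $I=I_r(y)$. By \eqref{e:whitney}, it is covered by at most $C$ balls of radius $r/8$ centered in it. We fix such a choice for every dyadic cube which contains a good point. This gives a family of regular pairs $(I_\alpha,x_\alpha)$, with sides $r_\alpha$, balls $B_\alpha=B_{r_\alpha}(x_\alpha)$ and error functions $e_\alpha$. Extend the $e_\alpha$ by zero. Then $\bar e=\sum r_\alpha^{1/2}e_\alpha$ has integral at most $C\delta^2$.

\step{Step 2: the slice.} Let $\{\varphi_i\}$ be a standard partition of unity at scale $r_0$ on $B_{R_0+3}$. Let $g_i(y)$ be the absolute difference between $\mu^y(\varphi_i)$ and the value of $\mu_{\delta^3}(\varphi_i)$ for the window centered at $y$. Apply \eqref{e:B2} and Lemma \ref{l:const} on balls of radius $\asymp\delta^3$. This gives $|\{g_i>t\}|\le a_i/t$, with $\sum a_i\le C\delta^2$. There are at most $\delta^{-C}$ indices, so $\sum\int\min\{g_i,1\}\le C\delta^2|\log\delta|$.

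We can therefore choose a good point $y_0$ at which $\sum g_i\le\delta^{3/2}$, and at which both $\bar e$ and its maximal function are at most $C\delta^2$. From now on $\cP$ refers to $y_0$, and we keep only those $\alpha$ with $y_0\in I_\alpha$. The \emph{local curves} are those given by Definition \ref{d:reg} at $y=y_0$. We have
\begin{equation}\label{e:err}
\sum_{r_\alpha\ge t}e_\alpha(y_0)\le C\delta^2t^{-1/2}.
\end{equation}

\step{Step 3: the slice and its averages.} For $r\le r'\le2r$, the radial field with $\Div Y=\chi_r-\chi_{r'}$ satisfies $|Y|\le Cr\chi_{r'}$. So \eqref{e:B2} and \eqref{e:good} give
\begin{equation}\label{e:wind}
|\mu_r(f)-\mu_{r'}(f)|\le C\delta^2\|f\|_\infty+Cr\delta\,\mu_{r'}(|\nabla^\perp f|^2)^{1/2}.
\end{equation}
Let $R\ge r_0$, and let $\zeta$ be a cut-off for a ball of radius $R$. We have $\mu_R(\zeta^2)\le CR$. Iterating \eqref{e:wind} with $f=\zeta^2$, we get $\mu_r(\zeta^2)\le CR$ for all $\delta^3\le r\le R$. By Step 2, also $\mu^{y_0}(B_R(x))\le CR$, with $C$ independent of $C_2$.

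Now let $f$ be supported in $B_R(x)$, with $|f|+R|\nabla f|\le1$. Summing \eqref{e:wind}, and approximating $f$ by a combination of the $\varphi_i$, we find
\begin{equation}\label{e:comp}
|\mu_r(f)-\mu^{y_0}(f)|\le C(\delta\sqrt R+r_0)\le C\delta R^{1/4}\qquad\text{for }\delta^3\le r\le R .
\end{equation}
The last bound also holds for even functions $\Psi(x,\tau)$ supported in $B_R(x)$ with $|\Psi|+R|\nabla_x\Psi|+|\nabla_\tau\Psi|\le1$, provided that $R\ge1000r_0$, that $r\le R/100$, and that the support has distance at least $R/3$ from $\cP$. Indeed, by \eqref{e:whitney} and a partition of unity, we may assume that the support lies in one $B_\alpha$ with $r_\alpha\ge R/24$. Apply \eqref{e:comp} to $f(x)=\Psi(x,\st(x))$, after extending $\Psi$ evenly to $\tau\in\R^m$. By Step 2, replacing $\Psi$ by $f$ changes either integral by at most $C(R\,\delta^2R^{-1/2})^{1/2}$.

\step{Step 4: gluing.} We choose, one at a time, a sphere about each $p\in\cP$ with radius in $(8r_0,9r_0)$, a sphere about each $x_\alpha$ with radius in $(r_\alpha/4,r_\alpha/2)$, and an outer sphere about $0$ with radius in $(R_0+1,R_0+2)$. A sphere of radius $t$ is required to satisfy two conditions.
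\begin{itemize}
\item[(a)] It has distance at least $ct$ from $\cP$.
\item[(b)] It meets the slice, and the local curves inside their balls $B_\alpha$, in at most $C$ points. These are transversal crossings and lie on no other sphere. At each of them, for every $B_\alpha$ containing it, the local curves of $B_\alpha$ have the same total multiplicity and the same tangent line as the slice, and they satisfy $|\Phi\dot\gamma-\sq|\le C\delta t^{-3/4}$.
\end{itemize}
Condition (a) holds for most radii. It implies that the sphere meets only balls with $r_\alpha\ge ct/9$, because $B_\alpha$ lies within $9r_\alpha$ of $\cP$. Then (b) holds for most radii, by the coarea inequality, the mass bound in Step 3 and \eqref{e:err}. Here we use that $\delta^2t^{-1/2}\ll t$ when $C_2$ is large.

Remove the balls about $\cP$ from the interior of the outer sphere. By \eqref{e:whitney}, the rest is covered by the interiors of the spheres about the $x_\alpha$. Assign each point to the first of these which contains it. In the cell assigned to $\alpha$, keep the local curves of $B_\alpha$. By (b), at each crossing between two cells the same number of arcs arrives from both sides, and we join them in pairs. We obtain finitely many curves, which are closed or end on the outer sphere or on a sphere about $\cP$. Each carries a piecewise defined momentum $\sq$ with $|\Phi\dot\gamma-\sq|\le\Phi/10$.

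Consider the region inside the outer sphere where $\dist(\cdot,\cP)\ge t$. There $\int|\Phi\dot\gamma-\sq|^2\le C\delta^2t^{-1/2}$. The jumps of $\sq$ there add up to at most $C\delta t^{-3/4}$, since there are boundedly many spheres of each dyadic size. If $t\ge9r_0$, the curves differ there from $\mu^{y_0}$ by a measure of total variation at most $C\delta^2t^{-1/2}$. In all of $B_{R_0+1}$ they differ from it by at most $Cr_0$.

The sum of all the jumps is at most $CC_2^{-3/4}$. So, if $C_2$ is large and $\imath$ is small, $\dot\gamma$ oscillates by at most $\frac12$ on any subarc of length at most $\imath$. In particular, closed curves are longer than $\imath$. The total length and the number of endpoints are bounded, and hence so is the number of curves.

\step{Step 5: chords.} Cut the curves into a bounded number of pieces of length at most $\imath/2$. Cut each piece again at a point closest to $p$, for each $p\in\cP$. Let $\cV$ consist of $\cP$ and all the endpoints. Replace each of the resulting arcs $\gamma:[0,l]\to\R^m$ by the short geodesic $c:[0,l]\to\R^m$ with the same endpoints, parametrized with constant speed. This defines $\Gamma$.

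By the choice of the cuts, $\dist(\gamma(t),\cP)\ge C^{-1}\max\{r_0,\min\{t,l-t\}\}$. Let $\sq_0$ be the continuous momentum which agrees with $\sq$ at the midpoint, and let $w=\Phi\dot\gamma-\sq_0$. On the part of $[0,l]$ at distance $\asymp t$ from the ends, Step 4 gives $\int|w|^2\le C\delta^2\max\{t,r_0\}^{-1/2}$. Summing over dyadic $t\ge r_0$, and using $|w|\le C$ on the rest, we get
\begin{equation}\label{e:w}
\int_0^l|w|^2\le C\delta^{4/3},\qquad\int_{J'}|w|\le C\delta|J'|^{1/4}\quad\text{for every interval }J'\subset[0,l].
\end{equation}
The pair $(\gamma,\sq_0)$ solves the geodesic system $\Phi\dot\gamma=\sq$, $\sq'=\nabla\Phi$ with residual $w$. Compare it, by Gronwall's lemma, with the geodesic tangent to $\gamma$ at a point where $|w|\le\fint|w|$. Then compare that geodesic with $c$. With $\sq_c=\Phi(c)\dot c/|\dot c|$, this gives
\begin{equation}\label{e:chord}
|\dot\gamma-\dot c|\le C\Big(|w|+\fint|w|\Big),\qquad|\sq_0-\sq_c|+|\sq_0'-\sq_c'|\le C\fint|w|\le C\delta l^{-3/4}.
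\end{equation}

\step{Step 6: conclusion.} By \eqref{e:w} and \eqref{e:chord}, $\|\gamma-c\|_{W^{1,1}}\le C\delta$. Together with Steps 3 and 4, this proves (ii); when $R<1000r_0$ it suffices to enlarge $C_R$.

Next, $\|\gamma-c\|^2_{H^1}\le C\delta^{4/3}$. The first variation of $\int f\Phi\,d\mathcal H^1$ at the geodesic $c$, with fixed endpoints, has density $\Phi\nabla^\perp f$. So Taylor's formula bounds $|\mu^{y_0}(f)-\Gamma(f)|$ by the right side of (iii). The same bound for $|\mu_r(f)-\mu^{y_0}(f)|$ follows from Step 2 and \eqref{e:wind}, because $\mu_{r'}(|\nabla^\perp f|^2)\le C(\sup_\Gamma|\nabla^\perp f|^2+\delta)$ by (ii). This proves (iii).

Assertion (i) is trivial if $R<1000r_0$. Otherwise let $v=\varphi\,e$, where $e$ is a unit vector and $\varphi$ is a standard cut-off, equal to $1$ within $R/3$ of $\mathcal C$ and to $0$ beyond $2R/3$. Then $e\cdot\sum_{\mathcal C}\mathsf f_p=\sum_{\rm arcs}[\sq_c\cdot v(\gamma)]_0^l$. On each arc, $v(\gamma)$ is supported in boundedly many intervals of length at most $C\min\{l,R\}$. By \eqref{e:chord}, replacing $\sq_c$ by $\sq_0$ therefore costs at most $C\delta R^{-3/4}$. Moreover,
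\[
[\sq_0\cdot v(\gamma)]_0^l=\int_\gamma\Psi\,\Phi\,d\mathcal H^1-\int_0^lw\cdot(v\circ\gamma)',\qquad\Psi=(\tau\cdot\nabla\varphi)(\tau\cdot e)+\varphi\,e\cdot\nabla\log\Phi .
\]
The last integral is $O(\delta R^{-3/4})$ by \eqref{e:w}. By Steps 3 and 4, applied separately to the two terms of $\Psi$, the first integrals add up to $\mu_{R/100}(\Psi)+O(\delta R^{-3/4})$. Finally, $|\mu_{R/100}(\Psi)|\le C\delta R^{-1/2}$ by \eqref{e:B1} and \eqref{e:good}.
\end{proof}

\section{Two lemmas on nets}\label{sec:finite}

Fix $R_1\le R_0$, a number $\cL_0$, and a finite multigraph, some of whose vertices are called \emph{ends}. A \emph{configuration} $p=(p_i)$ assigns distinct points of $B_{R_1}$ to the vertices, so that the ends lie on $\partial B_{R_1}$ and adjacent vertices are at distance at most $\imath$. Let $\cL(p)$ be the sum of the geodesic distances along the edges. A \emph{variation} is a family $v=(v_i)$ of vectors which are tangent to $\partial B_{R_1}$ at the ends. Set
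\[
\|v\|_p=\max_i|v_i|+\max_{i\ne l}\frac{|v_i-v_l|}{|p_i-p_l|^{3/4}},\qquad|\nabla\cL|(p)=\sup_{\|v\|_p\le1}D\cL(p)v .
\]
The squared geodesic distance is analytic near the diagonal, so all these objects are globally subanalytic. We use three standard facts \cite{vdDM}. This class is closed under first order definitions. It admits definable choice. Finally, a bounded globally subanalytic curve $p(s)$ has a convergent Puiseux expansion at $s=0^+$.

For such a curve of configurations, $p_i-p_l=s^{\beta_{il}}(u_{il}+o(1))$ with $\beta_{il}\ge0$ and $u_{il}\ne0$. Differentiating the expansions, we obtain, for some $\kappa>0$,
\begin{equation}\label{e:puiseux}
s(\dot p_i-\dot p_l)=\beta_{il}(p_i-p_l)+o(|p_i-p_l|),\qquad\|s\dot p\|_{p(s)}\le Cs^\kappa .
\end{equation}

\begin{lemma}\label{l:loj}
There are $\kappa_0>0$ and $C$ such that $|\cL(p)-\cL_0|\le C|\nabla\cL|(p)^{1+\kappa_0}$ whenever $|\cL(p)-\cL_0|\le\kappa_0$.
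\end{lemma}

\begin{proof}
Either $|\cL-\cL_0|$ takes no small positive value, and there is nothing to prove, or it takes all of them. In the second case, let $g(s)$ be the infimum of $|\nabla\cL|$ on $\{|\cL-\cL_0|=s\}$. Choose a subanalytic curve $p(s)$ in these sets with $|\nabla\cL|\le g(s)+s$. By \eqref{e:puiseux}, $s=|D\cL(p)\,s\dot p|\le C(g(s)+s)s^\kappa$. Hence $g(s)\ge cs^{1-\kappa}$ for small $s$.
\end{proof}

The second lemma says that a nearly critical net cannot balance forces which pull its nearby ends together.

\begin{lemma}\label{l:pull}
Fix $C_0\ge1$. Let $\mathcal Z$ be the set of all $(p,a,\cT,\delta)$, with $a,\cT,\delta\in(0,1)$ and $|\cL(p)-\cL_0|\le a\cT$, which have the following property. Let $K\ge1$, and let $v$ be a variation with $b:=\|v\|_p+a\le(C_0K^2)^{-1}$, such that any two ends with $|p_i-p_l|\le1/K$ satisfy
\begin{equation}\label{e:mono}
|v_i-v_l|\le K|p_i-p_l|,\qquad(v_i-v_l)\cdot(p_i-p_l)\ge|p_i-p_l|^2 .
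\end{equation}
Then
\begin{equation}\label{e:pull}
D\cL(p)v\le-\tfrac14\cT+C_0K^2(a\cT+b\delta).
\end{equation}
There is $\kappa_1>0$ such that $\cT\le a^{\kappa_1}\delta$ for all elements of $\mathcal Z$ with $a\le\kappa_1$.
\end{lemma}

\begin{proof}
The set $\mathcal Z$ is globally subanalytic, and we may assume that $a$ takes all small values on it. Let $g(s)$ be the supremum of $\min\{\cT/\delta,1\}$ on $\mathcal Z\cap\{a=s\}$. Choose a subanalytic curve in $\mathcal Z$ with $a=s$ and $\cT/\delta\ge g(s)/2$.

Let $v=Ms\dot p$, where $M\beta_{il}\ge2$ for all positive $\beta_{il}$. If $K$ is a large constant and $s$ is small, then $|p_i-p_l|\le1/K$ implies $\beta_{il}>0$. So, by \eqref{e:puiseux}, $v$ satisfies \eqref{e:mono} and $b\le Cs^\kappa$. The Puiseux expansion of $\cL(p(s))-\cL_0$ gives $|D\cL(p)v|\le C|\cL-\cL_0|\le Cs\cT$. Therefore \eqref{e:pull} yields $\cT\le Cs^\kappa\delta$, that is, $g(s)\le Cs^\kappa$.
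\end{proof}

\section{The ends, and proof of Theorem \ref{thm:loj}}\label{sec:ends}

It suffices to prove the following statement about sequences.

\begin{proposition}\label{p:seq}
Let $V_j$ satisfy the hypotheses of Theorem \ref{thm:loj} with $\delta_j\to0$, and let $\mathcal F(V_j)\to\Theta$. Then there is $\kappa>0$ such that $|\mathcal F(V_j)-\Theta|\le\delta_j|\log\delta_j|^{-1-\kappa}$ along a subsequence.
\end{proposition}

Indeed, let $\mathcal S$ be the set of all such limits $\Theta$. It is bounded. If it had an accumulation point $\Theta$, there would be a sequence with $\delta_j\le|\mathcal F(V_j)-\Theta|\to0$, contrary to the proposition. So $\mathcal S$ is finite. If Theorem \ref{thm:loj} failed for $\kappa=1/j$ for all $j$, the counterexamples would also contradict the proposition.

We now fix a sequence as in Proposition \ref{p:seq}, drop the index, and pass to subsequences freely. Constants may depend on the sequence.

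\subsection{The tilt far from the origin}
Let $\sL=|\log\delta|$ and $\sigma=|x|^2/4$. We use only the region $\sigma\le\frac32\sL+2$. On its intersection with $\{|y|<10k\}$ we have $\int\ee^2\dV\le C\delta^{7/20}$, by \eqref{e:hyp}. For $\chi\ge0$ supported in $\{|y|<10k\}$ with $\int\chi=1$, define measures on the $\sigma$-axis by
\[
\sM_\chi=\sigma_\sharp(\chi\sqrt\sigma\,\|V\|),\qquad\sE_\chi=\sigma_\sharp(\chi\sqrt\sigma\,\ta^2\|V\|).
\]
For the product of a ray with $\R^{k-1}$, we have $\sM_\chi=d\sigma$. Inequality \eqref{e:B1} with $v=\psi(\sigma)\theta/\Phi$, where $\psi$ is supported in $\{\sigma\ge1\}$, reads
\begin{equation}\label{e:radial}
\begin{split}
\Big|\int\psi'\,d(\sM_\chi-\sE_\chi)&-\int\Big(1-\frac1{2\sigma}\Big)\psi\,d\sE_\chi\Big|\\
&\le C\int(|\psi|+|\psi'|)\big(\chi\sqrt\sigma\,\ee^2+(\chi+|\nabla\chi|)\ee\,\ta\big)\dV .
\end{split}
\end{equation}

\begin{lemma}\label{l:unif}
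For all $\chi$ whose $C^1$ norm is bounded by a fixed power of $\sL$,
\begin{equation}\label{e:total}
\sE_\chi([2,\tfrac32\sL])\le C,\qquad\sM_\chi([\sigma,\sigma+1])\le C\quad\text{for }2\le\sigma\le\tfrac32\sL-1 .
\end{equation}
For two such functions $\chi$ and $\chi'$, we have $\int b\,d(\sE_\chi-\sE_{\chi'})\to0$, uniformly for $b$ supported in $[2,\frac54\sL]$ and bounded in $C^1$.
\end{lemma}

\begin{proof}
For $\psi$ bounded in $C^1$, the right side of \eqref{e:radial} is $O(\delta^{1/6})$. By \eqref{e:B2} with $f=\psi\sqrt\sigma/\Phi$, so is $\int\psi\,d(\sM_\chi-\sM_{\chi'})$. In particular $\sM_\chi([1,3])\le C$. In \eqref{e:radial}, let $\psi$ increase from $0$ to $1$ on $[1,2]$ and return to $0$ on a later interval of length three. Since $\sM_\chi\ge\sE_\chi$, this gives \eqref{e:total}.

Given $b$, solve $\psi'+(1-\frac1{2\sigma})\psi=b$ with $\psi(2)=0$. The solution decays exponentially beyond $\frac54\sL$, so we may cut it off at $\frac32\sL$. Then \eqref{e:radial} gives $\int b\,d\sE_\chi=\int\psi'd\sM_\chi+o(1)$, and the right side is independent of $\chi$ up to $o(1)$.
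\end{proof}

Along a geodesic, $\Phi\,x\wedge\tau$ is constant, so $\ta^2$ grows roughly like $e^{2\sigma}$. The next lemma shows that the same holds for $V$ as long as the tilt is small.

\begin{lemma}\label{l:growth}
Let $\chi$ be a window supported in $\{|y|<5k\}$ with $\int\chi=1$, and let $\lambda\in[\frac32,2)$. There is $\eps_1>0$ with the following property. Let $\sigma_0\ge10$ be fixed, let $\sigma_0+3\le\sigma_*\le\sL$, and suppose that $\sE_\chi([\sigma_0-4,\sigma_*+4))\le\eps_1$. Then, for large $j$,
\begin{equation}\label{e:growth}
\sE_\chi([\sigma,\sigma+1])\le Ce^{-\lambda(\sigma_*-\sigma)}\qquad\text{for }\sigma_0\le\sigma\le\sigma_*,
\end{equation}
with $C$ independent of $\sigma_*$ and of the center of $\chi$.
\end{lemma}

\begin{proof}
Let $\sigma_0\le\sigma_1\le\sigma_*$, and dilate $V$ by $\sqrt{\sigma_1}$. Near $\sigma=\sigma_1$ we then have $|h|\le C+\ee$, and unit intervals in $\sigma$ have length comparable to $1$. Apply Lemma \ref{l:unif} with functions $\chi'$ at scale $\sigma_1^{-1/2}$. It shows that the hypotheses of Proposition \ref{p:holes} hold, for any given $\eps$, if $\eps_1$ is small.

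Let $\mathsf N=\sigma_\sharp(\chi\sqrt\sigma\sqrt{1-\ta^2}\,\|V\|)$. By \eqref{e:holes} and the area formula, on $[\sigma_1,\sigma_1+1]$ both the total variation of $\mathsf N-Q\,d\sigma$ and the part of $\sM_\chi$ coming from $\{\ta>\frac12\}$ are at most
\[
C\eps\,\sE_\chi([\sigma_1,\sigma_1+1])+C_\eps\sqrt{\sigma_1}\,\delta^2e^{11\sigma_1/10}.
\]
Comparing overlapping intervals, we see that $Q$ does not depend on $\sigma_1$.

We have $\sqrt{1-\ta^2}-(1-\ta^2)=\omega\ta^2$, where $0\le\omega\le\frac12$, and $\omega\ge\frac13$ if $\ta\le\frac12$. In \eqref{e:radial} take
\[
\psi=\psi_0\min\{\sigma-\sigma_0,1,\sigma_*-\sigma\}_+,\qquad\psi_0=e^{-\lambda\max\{\sigma,\sigma_\lambda\}},
\]
where $\sigma_\lambda\ge\sigma_0+1$ is a large constant. Then $|\psi'|\le3\psi_0$. For $\sigma_0<\sigma<\sigma_*-1$ and $\ta\le\frac12$ we have $(1-\frac1{2\sigma})\psi+\omega\psi'\ge c(\lambda)\psi_0$, because $\lambda<2$. Since $\int\psi'Q\,d\sigma=0$, we find that $A=\int_{[\sigma_0,\sigma_*]}\psi_0\,d\sE_\chi$ satisfies
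\[
c(\lambda)A\le C\eps A+C\delta\sqrt A+C_\eps\delta^2+Ce^{-\lambda\sigma_*}.
\]
Choose $\eps$ small, independently of $\sigma_0$, and note that $\delta^2\le e^{-\lambda\sigma_*}$. Together with \eqref{e:total}, this gives \eqref{e:growth}.
\end{proof}

\subsection{Proof of Proposition \ref{p:seq}}

\step{Step 1: the compact part.} For a fixed window, $\sE_\chi$ converges to a finite measure $\sE_\infty$ on $[2,\infty)$. Choose $\sigma_0$ with $\sE_\infty([\sigma_0-4,\infty))<\eps_1$, where $\eps_1$ corresponds to $\lambda=\frac32$. Lemma \ref{l:growth} applies for every fixed $\sigma_*$, and hence $\sE_\infty=0$ on $(\sigma_0,\infty)$. By Lemma \ref{l:unif}, the same is true for every window.

Apply Theorem \ref{thm:net} with $R_0=2\sqrt{\sigma_0+20}$ and with a constant multiple of $\delta$. We may assume that the vertices converge. So there is a fixed annulus $\mathcal A=\{||x|-R_1|\le R\}$ whose $2R$-neighborhood contains no vertices and lies in $\{\sigma_0+10<\sigma<\sigma_0+20\}$. From now on $\chi$ denotes the window $\chi_{R/100}$ of Theorem \ref{thm:net}, and we write $\sM,\sE$ for $\sM_\chi,\sE_\chi$.

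Apply Theorem \ref{thm:net}(ii) to the product of $\ta$ with a cut-off, and use that $\Phi\,x\wedge\tau$ is constant on each arc. This gives
\begin{equation}\label{e:nettilt}
\sup_{\Gamma\cap\mathcal A}\ta\le C\delta+C\,\sE([\sigma_0+10,\sigma_0+20])^{1/2}\to0 .
\end{equation}
So the arcs which meet $\mathcal A$ cross it almost radially. Cut them at $\partial B_{R_1}$. The part of $\Gamma$ in $B_{R_1}$ is then a configuration $p$ as in Section \ref{sec:finite}. We may assume that the multigraph is fixed and that $\cL(p)\to\cL_0$.

Let $\kappa_0$ be given by Lemma \ref{l:loj}. Choose $\lambda\in[\frac32,2)$ with $\frac\lambda2(1+\kappa_0)>1$, and let $\eps_1$ be given by Lemma \ref{l:growth}. Let $\sigma_*$ be the largest number not exceeding $\sL$ with $\sE([\sigma_0+1,\sigma_*+4))\le\eps_1$. Then $\sigma_*\to\infty$, and \eqref{e:growth} holds for $\sigma\ge\sigma_0+5$. Set
\[
\eta=e^{-\lambda\sigma_*/2}\ge e^{-\sigma_*}\ge\delta,\qquad\varpi(\sigma)=e^{-\sigma}\sigma^{-1/2}.
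\]
By \eqref{e:nettilt}, $\ta\le C\eta$ on $\Gamma\cap\mathcal A$.

Let $v$ be a variation. The vertices other than the ends contribute at most $C\delta\|v\|_p$ to $|D\cL(p)v|$. To see this, write each $v_i$ as a telescoping sum along a minimal spanning tree of these vertices. Removing an edge of length $R'$ from the tree leaves two sets at distance at least $R'$, so Theorem \ref{thm:net}(i) applies to each term. The ends contribute at most $C\eta\|v\|_p$. Hence $|\nabla\cL|(p)\le C\eta$, and Lemma \ref{l:loj} gives
\begin{equation}\label{e:core}
|\cL(p)-\cL_0|\le Ce^{-(1+c)\sigma_*}\qquad\text{for some }c>0 .
\end{equation}

\step{Step 2: the Gaussian area.} Let $\gamma(y)=(4\pi)^{-(k-1)/2}e^{-|y|^2/4}$. There is a field $Y$ with $\Div Y=\gamma-\chi$ and $|Y|+|DY|\le C\gamma$. Use \eqref{e:B2} with $f=1$, cutting off $f$ and $Y$ where $|x|^2/4$, respectively $|y|^2/4$, reaches $\frac32\sL$. By \eqref{e:hyp} and the area bound,
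\[
\big|\sqrt{4\pi}\,\mathcal F(V)-\mu_\chi(1)\big|\le C\delta^{4/3}.
\]
Here and below, all integrals against $\mu_\chi$ and all test fields are cut off at $\sigma=\frac32\sL$. This causes errors $O(\delta^{4/3})$.

Let $\zeta(\sigma)$ increase from $0$ to $1$ across $\mathcal A$, and set
\[
\cT=\mu_\chi(\zeta\ta^2)=\int\zeta\varpi\,d\sE,\qquad\Pi(\sigma)=\int_\sigma^\infty\varpi .
\]
By \eqref{e:total} and \eqref{e:growth}, we have $\cT\le C\varpi(\sigma_*)$ and $\int\zeta\varpi\sigma^{-1}d\sE\le C\varpi(\sigma_*)/\sigma_*$. Taking $\psi=\zeta\Pi$ in \eqref{e:radial} gives
\[
\mu_\chi(\zeta)=\int\zeta\varpi\,d\sM=\int\zeta'\Pi\,d\sM+\int\zeta\Big(\varpi-\Big(1-\frac1{2\sigma}\Big)\Pi\Big)d\sE+O\big(\eta^2+\delta^{4/3}+\delta^{9/10}\sqrt\cT\big).
\]
The leading terms in the last integrand cancel: $|\varpi-(1-\frac1{2\sigma})\Pi|\le C\varpi/\sigma$. Therefore $\mu_\chi(1)=\mu_\chi(f)+O(\varpi(\sigma_*)/\sigma_*)$, where $f=1-\zeta+\zeta'\Pi/\varpi$.

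By Theorem \ref{thm:net}(iii), $\mu_\chi(f)=\Gamma(f)+O(\delta^{4/3}+\eta^2)$. The function $f$ is radial and $\ta\le C\eta$ on $\Gamma\cap\mathcal A$, so $\Gamma(f)-\cL(p)$ is within $C\eta^2$ of a constant independent of $j$. Combining these estimates with \eqref{e:core}, and identifying the constant by letting $j\to\infty$, we obtain
\begin{equation}\label{e:energy}
|\mathcal F(V)-\Theta|\le C\varpi(\sigma_*)/\sigma_* .
\end{equation}
If $\sigma_*=\sL$, the right side is $C\delta\sL^{-3/2}$, and the proposition follows. So assume that $\sigma_*<\sL$. Then $\sE([\sigma_0+1,\sigma_*+4])\ge\eps_1$, and hence $\cT\asymp\varpi(\sigma_*)$. We shall verify the hypothesis of Lemma \ref{l:pull} with $a=\sigma_*^{-1/36}$.

\step{Step 3: the tilt is located near the directions of the ends.} Let $\theta_i=p_i/R_1$ for the ends $p_i$, and let $\Delta(\theta)=\min_i|\theta-\theta_i|$. We claim that
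\begin{equation}\label{e:loc}
\mu_\chi\big(\zeta\ta^21_{\{\Delta\ge a\}}\big)\le Ca\cT .
\end{equation}
Let $f(\theta)\in[0,1]$ vanish where $\Delta\le\frac12\sigma_*^{-1/4}$ and equal $1$ where $\Delta\ge\sigma_*^{-1/4}$, with $|\nabla f|\le C\sigma_*^{1/4}$. Let $\psi$ be $\zeta$, cut off monotonically just after $\frac54\sigma_*$. Repeat the derivation of \eqref{e:radial} with $v=\psi(\sigma)f(\theta)\theta/\Phi$. The term coming from the outer cut-off has a favorable sign. The term coming from $\zeta'$ is $O(\delta\sigma_*^{1/4})$ by Theorem \ref{thm:net}(ii), because $f=0$ on $\Gamma\cap\mathcal A$. Using \eqref{e:total} and \eqref{e:growth}, we find
\[
\int\psi f\chi\sqrt\sigma\,\ta^2\dV\le C\sigma_*^{1/4}\sum_{i\ge\sigma_0+5}\frac{\sE([i,i+1])^{1/2}}i+C\delta^{1/6}\le C\sigma_*^{-1/4}.
\]
Use this estimate for $\sigma_*-t\le\sigma\le\frac54\sigma_*$. Use \eqref{e:growth} for smaller $\sigma$, and \eqref{e:total} for larger $\sigma$. The left side of \eqref{e:loc} is then at most $C\varpi(\sigma_*)(e^{2t}\sigma_*^{-1/4}+e^{-t/4}+e^{-\sigma_*/4})$. The choice $e^t=\sigma_*^{1/9}$ proves the claim.

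\step{Step 4: the forces on the ends.} Let $\sv$ be a $C^1$ tangent field on $\mathbb S^{m-1}$, and let $\tau'=\tau-(\tau\cdot\theta)\theta$, so that $|\tau'|=\ta$. For the field $\zeta|x|\sv(\theta)$, the integrand in \eqref{e:B1} is
\[
\Psi+\zeta\,\tau'\cdot D\sv\,\tau',\qquad\text{where }\Psi=(\tau\cdot\nabla\zeta)\,|x|\,\sv\cdot\tau' .
\]
By \eqref{e:hyp}, the right side of \eqref{e:B1} is at most $C\delta\|\sv\|_\infty+C\delta^{4/3}\|\sv\|_{C^1}$.

To compare $\mu_\chi(\Psi)$ with $\Gamma(\Psi)$, truncate $\tau'$ at length $C\eta$. This changes nothing on $\Gamma$. The truncated function has Lipschitz constant at most $C(\|\sv\|_\infty+\eta\|\sv\|_{C^1})$, and the remainder is at most $C\|\sv\|_\infty|\nabla\zeta|(\ta-C\eta)_+$. Theorem \ref{thm:net}(ii) applies to both. Along an arc crossing $\mathcal A$, $\theta$ varies by $O(\eta)$, and $\Phi|x|\sv\cdot\tau'=(\Phi\,x\wedge\tau)\cdot(\theta\wedge\sv)$, where the first factor is a constant of size $O(\eta)$. Thus $\Gamma(\Psi)$ is, up to $C\eta^2\|\sv\|_{C^1}$, the derivative of $\cL$ when the ends move with velocities $R_1\sv(\theta_i)$. Together with Step 1, this shows that every variation $v$ with $v_i=R_1\sv(\theta_i)$ at the ends satisfies
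\begin{equation}\label{e:force}
D\cL(p)v\le-\mu_\chi(\zeta\,\tau'\cdot D\sv\,\tau')+C\delta(\|v\|_p+\|\sv\|_\infty)+C(\eta^2+\delta^{4/3})\|\sv\|_{C^1}.
\end{equation}

\step{Step 5: conclusion.} Let $v$, $K$ and $b$ be as in Lemma \ref{l:pull}. Divide the ends into groups of diameter at most $1/K$ and at mutual distance at least $c/K$. We extend $v$ monotonically near each group, by Minty's trick \cite{Minty}. By \eqref{e:mono}, on a group the map $\theta_i\mapsto\theta_i-K^{-2}v_i/R_1$ has Lipschitz constant at most $\sqrt{1-K^{-2}}$. Let $\mathsf k$ be a Kirszbraun extension of this map to $\R^m$, and set $\tilde\sv=K^2(\mathrm{id}-\mathsf k)$. Then $\tilde\sv(\theta_i)=v_i/R_1$, $\Lip\,\tilde\sv\le2K^2$, and $\xi\cdot D\tilde\sv\,\xi\ge\frac12|\xi|^2$ for all $\xi$.

Take the tangential part of $\tilde\sv$ on the sphere. This changes the quadratic form by $-(\tilde\sv\cdot\theta)|\xi|^2$, and $|\tilde\sv|\le CK^2b$ within $2b$ of the group. Cut off between distances $b$ and $2b$ from the group, and add over the groups. If $C_0$ is large, the resulting field $\sv$ satisfies
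\[
\|\sv\|_\infty\le CK^2b,\qquad\Lip\,\sv\le CK^2,\qquad\tau'\cdot D\sv\,\tau'\ge\tfrac14\ta^2\quad\text{on }\{\Delta<a\}.
\]
We may use it in \eqref{e:force} after mollifying $\mathsf k$ and passing to the limit. Since $\eta^2+\delta^{4/3}\le a\cT$, inequalities \eqref{e:loc} and \eqref{e:force} give \eqref{e:pull} with a fixed $C_0$. Also $|\cL(p)-\cL_0|\le a\cT$, by \eqref{e:core}. Lemma \ref{l:pull} now yields
\[
\varpi(\sigma_*)\le C\cT\le C\delta\,\sigma_*^{-\kappa_1/36}.
\]
In particular $\sigma_*\ge\sL/2$. By \eqref{e:energy}, $|\mathcal F(V)-\Theta|\le C\delta\,\sL^{-1-\kappa_1/36}$. This proves Proposition \ref{p:seq}, and with it Theorem \ref{thm:loj}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Now let $k\ge1$, and let $\mathcal S$ and $\kappa$ be given by Theorem \ref{thm:loj}. Let $\mathcal N_{t_0}$ be the Borel set of points at which the conclusion of Theorem \ref{thm:main} fails, and suppose that the theorem is false. If $k\ge2$, Frostman's lemma gives a probability measure $\nu$, with compact support in $\mathcal N_{t_0}$, such that $\nu(B_r(X))\le Cr^d$ for some $d>k-2$. If $k=1$, let $\nu$ be the Dirac mass at a point of $\mathcal N_{t_0}$. We shall show that the conclusion holds on a set of positive $\nu$-measure, which is a contradiction.

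\step{Step 1: monotonicity.} For $X_0\in\mathrm{spt}\,\nu$, let $\rho=(4\pi(t_0-t))^{-k/2}e^{-|X-X_0|^2/4(t_0-t)}$ and $\phi=h-S^\perp\nabla\log\rho$. Test (A4) with $f\rho$, where $f\ge0$. Huisken's computation gives
\begin{equation}\label{e:huisken}
\int f\rho\,d\|V_t\|\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\rho\,\big[(\nabla f-f\phi)\cdot(\phi+S^\perp u)+\partial_tf+\nabla f\cdot\nabla\log\rho\big]\,d\|V_t\|\,dt .
\end{equation}
Let $\zeta\in C_c^\infty(U;[0,1])$ be equal to $1$ near $\mathrm{spt}\,\nu$. By (A2), (A3) and H\"older's inequality, $\int_{t_0-r^2}^{t_0}\int\zeta\rho|u|^2\le Cr^{2\alpha}$; compare \cite[Proposition 6.2]{KT}. Set $r_j=b^{-j}$, where the integer $b\ge2$ is chosen below. For large $j$, define
\[
W_j(X_0)=\int\zeta\rho\,d\|V_{t_0-r_j^2}\|-\Theta(X_0,t_0)+C'r_j^{2\alpha},\qquad\Delta_j=W_j-W_{j+1}.
\]
If $C'$ is large, then \eqref{e:huisken} with $f=\zeta$ gives
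\begin{equation}\label{e:drop}
\Delta_j(X_0)\ge r_j^{2\alpha}+\frac12\int_{t_0-r_j^2}^{t_0-r_{j+1}^2}\!\!\int\zeta\rho|\phi|^2\,d\|V_t\|\,dt .
\end{equation}
Thus $W_j$ decreases to $0$. By Egorov's theorem, after restricting and renormalizing $\nu$, we may assume that the convergence is uniform on $\mathrm{spt}\,\nu$.

Suppose that $\sum_j\sqrt{\Delta_j(X_0)}<\infty$. In \eqref{e:huisken} take $f=f_0((X-X_0)/\sqrt{t_0-t})$, with $0\le f_0\in C^2_c$. The last two terms cancel. By \eqref{e:drop} and the Cauchy--Schwarz inequality, the remaining terms are integrable up to time $t_0$. So the bounded function $t\mapsto\int f\rho\,d\|V_t\|$ is the sum of a nonincreasing function and a convergent one. Hence the limit in Theorem \ref{thm:main} exists at $X_0$.

\step{Step 2: spanning cubes.} Consider the $b$-adic cubes $q$ with $\nu(q)>0$; those of generation $j$ have side $r_j$. Call a child $q'$ of $q$ \emph{heavy} if $\nu(q')\ge b^{-2n}\nu(q)$. In each heavy child, choose a point of $\mathrm{spt}\,\nu$ at which $\Delta_j\le b^{2n}\fint_q\Delta_j\,d\nu$. Call $q$ \emph{spanning} if the chosen points do not all lie within $r_{j+1}$ of one affine $(k-2)$-plane. If $k=1$, every cube is spanning. Let $N_J(X)$ be the number of spanning cubes of generation less than $J$ which contain $X$. We claim that, for suitable $b$ and $c\in(0,\frac14]$,
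\begin{equation}\label{e:ld}
\nu(\{N_J<2cJ\})\le Ce^{-J}.
\end{equation}
This is clear for $k=1$. Let $k\ge2$. For every cube, $\sum_{q'}\nu(q')^{1/2}\le b^{n/2}\nu(q)^{1/2}$, where the sum is over its children. A cube which is not spanning has at most $C_nb^{k-2}$ heavy children, so for it the factor $b^{n/2}$ improves to $C_nb^{(k-2)/2}$. By induction, the sum of $\nu(q)^{1/2}b^{-nN_J/2}$ over generation $J$ is at most $C(C_nb^{(k-2)/2})^J$. Since $\nu(q)\le Cb^{-dJ}$, the left side of \eqref{e:ld} is at most $C(C_nb^{nc+(k-2-d)/2})^J$. It remains to take $c=(d-k+2)/4n$ and $b$ large.

\step{Step 3: the inequality at a spanning cube.} Let $X_0\in\mathrm{spt}\,\nu$ lie in a spanning cube $q$ of large generation $j$. Among the chosen points we can select $X_1,\dots,X_{k-1}$ so that each $X_i$ has distance at least $r_{j+1}$ from the affine span of $X_0,\dots,X_{i-1}$. Let
\[
\delta^2=\delta_j(X_0)^2=C''\Big(\Delta_j(X_0)+\fint_q\Delta_j\,d\nu\Big),
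\]
with $C''$ large. Then $\delta_j\to0$ uniformly, and $\delta_j\ge r_j^\alpha$.

By \eqref{e:drop}, there is a time $t\in[t_0-r_j^2,t_0-\frac12r_j^2]$ at which $V_t$ is integral and $r_j^2\int\zeta\rho|\phi|^2d\|V_t\|\le C\sum_i\Delta_j(X_i)$ for each of the $k$ centers. Let $V=(\iota_{X_0,\sqrt{t_0-t}})_\sharp V_t$. Rotate so that the rescaled points $\tilde X_i$ span $\{0\}\times\R^{k-1}$. The rescaled fields $\phi$ are $h+\frac12S^\perp(X-\tilde X_i)$, and their differences are $\frac12S^\perp\tilde X_i$. So $\ee$ is at most $C(1+|X|)$ times the sum of their norms. Moreover, $(1+|X|)^2e^{-11|X|^2/40}\le Ce^{-|X-\tilde X_i|^2/4}$. Since $|\log\delta|^{1/2}r_j\to0$, hypothesis \eqref{e:hyp} holds.

By \eqref{e:huisken} and (A2), $\mathcal F(V)=\Theta(X_0,t_0)+W_j(X_0)+O(\delta^2)$. Theorem \ref{thm:loj} therefore gives
\[
\dist\big(\Theta(X_0,t_0)+W_j(X_0),\mathcal S\big)\le C\delta_j|\log\delta_j|^{-1-\kappa}.
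\]
By \eqref{e:ld}, $\nu$-a.e.\ $X_0$ lies in infinitely many spanning cubes. At such a point $\Theta(X_0,t_0)\in\mathcal S$, and some subsequential limit of the rescaled measures is invariant along a $(k-1)$-dimensional subspace. The set $\mathcal S$ is finite and $W_j\to0$ uniformly, so the distance above equals $W_j(X_0)$ for all $j$ beyond a fixed index. The function $\Xi(w)=w^2|\log w|^{2+2\kappa}$ is convex and increasing near $0$. We conclude that
\begin{equation}\label{e:disc}
\Xi(W_j)\le C\delta_j^2\qquad\text{$\nu$-a.e.\ on the spanning cubes of large generation }j .
\end{equation}

\step{Step 4: summation.} Let $a_J=\int W_J\,d\nu$. If $N_J(X)\ge2cJ$, then \eqref{e:disc} holds at $X$ for at least $cJ-1$ indices $j\in[cJ,J)$, and $W_J\le W_j$ for each of them. Also $\sum_{j\ge cJ}\int\delta_j^2\,d\nu\le Ca_{\lceil cJ\rceil}$. By Jensen's inequality and \eqref{e:ld},
\[
\Xi(a_J)\le\frac CJ\,a_{\lceil cJ\rceil}+Ce^{-J}.
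\]
In particular $a_J\le CJ^{-1/2}$, so $|\log a_J|\ge\frac13\log J$ for large $J$. The numbers $\xi_J=a_JJ(\log J)^{2+2\kappa}$ then satisfy $\xi_J^2\le C\xi_{\lceil cJ\rceil}+C$, and hence they are bounded. By the Cauchy--Schwarz inequality on the blocks $2^i\le j<2^{i+1}$,
\[
\int\sum_j\sqrt{\Delta_j}\,d\nu\le\sum_i\big(2^ia_{2^i}\big)^{1/2}\le C\sum_ii^{-1-\kappa}<\infty .
\]
By Steps 1 and 3, the conclusion of Theorem \ref{thm:main} holds at $\nu$-a.e.\ point. This is the desired contradiction. \qed

\section{Concluding remarks}\label{sec:remarks}

Theorem \ref{thm:main} concerns uniqueness only. It does not say that the flow is a deformation of its tangent flow, as \cite{ST} does for triple junctions. For $k\ge2$ it also does not decide whether a given point is exceptional. To remove the exceptional set for surfaces by this method, one would need an inequality like Theorem \ref{thm:loj} near arbitrary two-dimensional shrinkers. Their topology is not controlled by their area, so the reduction to finitely many parameters in Section \ref{sec:net} has no evident analogue.

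The logarithm in Theorem \ref{thm:loj} comes only from the ends; on the compact part, Lemma \ref{l:loj} gains a power. We expect that the logarithm cannot be avoided. A formal computation for two rays joined by a distant grim reaper, the configuration of \cite{AV}, gives an excess of Gaussian area of order $\delta|\log\delta|^{-2}$. We have not proved this, and we do not know the best value of $\kappa$.

Finally, our constants are not effective, and we have no description of the finite set $\mathcal S$. It would be interesting to bound its cardinality in terms of $n$ and $\Lambda$.

\end{document}
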